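\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[top=3cm,bottom=3.5cm,left=2.8cm,right=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\lip}{\mathrm{Lip}}
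\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Ricci curvature and dimension-free transportation inequalities for subelliptic heat kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove gradient bounds for subelliptic heat semigroups on Lie groups, with constants that depend only on the step and on one curvature parameter. No dimension enters, either of the group or of its commutator subgroup. These bounds yield Wasserstein, Hellinger--Kantorovich and entropic contraction inequalities. On Carnot groups we also prove a converse: Wasserstein contraction, Talagrand's inequality and the Poincar\'e inequality are each quantitatively equivalent to a lower bound on the Ricci curvature of Popp's metric. Under this curvature bound we obtain a Cameron--Martin theorem for Carnot groups of any step, all of whose layers may be infinite-dimensional. In that setting H\"ormander's condition alone does not suffice.
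\end{abstract}

\tableofcontents

\section{Introduction}

Our aim is to identify the geometric quantity that governs, independently of the dimension, the transportation inequalities studied by F.~Baudoin and N.~Eldredge \cite{BE} in the case of a subelliptic heat semigroup $P_t$. Their work, following \cite{Kuwada,LS}, translates functional inequalities into contraction properties on the space of probability measures. Thus the gradient bound
\begin{equation}\label{grad-intro}
|\nabla P_tf|\le C\,(P_t|\nabla f|^p)^{1/p}
\end{equation}
corresponds to the Wasserstein contraction
\begin{equation}\label{W-intro}
W_q(\nu_0P_t,\nu_1P_t)\le C\,W_q(\nu_0,\nu_1),\qquad \tfrac1p+\tfrac1q=1,
\end{equation}
and a reverse Poincar\'e inequality corresponds to a Hellinger--Kantorovich contraction. For applications in high or infinite dimension, one needs to know what controls the constants. On a complete Riemannian manifold the answer is given by von Renesse and Sturm \cite{vRS}: the semigroup $e^{t\Delta}$ satisfies \eqref{W-intro} with $C=e^{Kt}$ exactly when $\Ric\ge-K$.

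Much less is known for sub-Laplacians. Inequality \eqref{grad-intro} with $p>1$ was proved by Driver and Melcher \cite{DM} on the Heisenberg group and by Melcher \cite{Melcher} on general Lie groups. The case $p=1$ was treated on the Heisenberg and H-type groups in \cite{Li,BBBC,Eldredge}, and very recently on all groups of polynomial growth in \cite{LY}; see also \cite{Friz} for Talagrand's inequality in step two. The constants in these results depend on the group. The published dimension-free versions that we know of come from taking products and quotients of fixed groups, as in \cite{GL}. The generalized curvature-dimension inequality of Baudoin and Garofalo \cite{BG} does give dimension-free \emph{reverse} inequalities \cite{BB}, but it is essentially confined to step two, and the gradient bounds it produces have vertical derivatives on the right side. In higher step, the reverse Poincar\'e inequality of \cite{BB2} involves the homogeneous dimension.

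Our first main result is Theorem \ref{main}. Let $X_1,\dots,X_n$ be left-invariant vector fields on a connected Lie group, whose brackets of length at most $s$ span the Lie algebra. We equip the Lie algebra with Popp's inner product (Definition \ref{kappa-def}) and set
\begin{equation}\label{kappa}
\kappa=\max\Big\{\Big\|\sum_iA_i^*A_i\Big\|,\ \Big\|\sum_iA_iA_i^*\Big\|\Big\},\qquad A_i=\ad X_i.
\end{equation}
We show that \eqref{grad-intro} holds for $p>1$ and $t\le1$ with a constant depending \emph{only on $p$, $s$ and $\kappa$}. On Carnot groups it holds for all $t>0$. Wasserstein, Hellinger--Kantorovich and entropic contraction inequalities follow, together with Talagrand's inequality, all with constants of the same kind (Corollary \ref{consequences}).

Our second main result, Theorem \ref{equivalence}, is that on Carnot groups this hypothesis is also necessary. There, a bound on $\kappa$ amounts to a lower bound on the Ricci curvature of Popp's Riemannian metric, which is canonically determined by the sub-Riemannian structure. For groups of a given step we thus obtain the quantitative equivalences
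\begin{equation*}
\Ric\ge-K\iff\text{Wasserstein contraction}\iff\text{Talagrand}\iff\text{Poincar\'e},
\end{equation*}
where the last three refer to the \emph{subelliptic} heat kernel, distance and gradient. This is a counterpart of the von Renesse--Sturm theorem in every step.

We give an application to convergence to equilibrium in Section \ref{equilibrium-sec}, and turn to infinite dimensions in Section \ref{quasi-sec}. For elliptic heat kernel measures, Driver and Gordina \cite{DG2} showed that lower Ricci bounds lead to quasi-invariance. In the subelliptic case, quasi-invariance was proved in \cite{BGM,DEM}, and revisited in \cite{BE}, for groups of step two with a finite-dimensional second layer. Driver, Eldredge and Melcher \cite[Section 9]{DEM} ask what happens when that layer is infinite-dimensional, and what happens in higher step. Theorem \ref{CM} treats both situations at once. If the Ricci curvature is bounded below, then a translate of the heat kernel measure is equivalent to it when the translation belongs to an explicit Cameron--Martin subgroup, and is singular to it otherwise. Without the curvature bound, even a horizontal translation can be singular (Proposition \ref{free}).

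The key tool is a right inverse for the Malliavin derivative of Brownian motion, constructed without inverting the Malliavin matrix (Proposition \ref{inverse}). The lowest eigenvalue of that matrix admits no dimension-free bound, as one sees on a product of many Heisenberg groups. We instead build explicit approximate inverses out of the quadratic variation, and correct their errors on a sequence of shrinking time intervals. The idea of iterating approximate controls comes from Hairer and Mattingly \cite{HM}, and that of shrinking the intervals from Lebeau and Robbiano \cite{LR}. The errors are measured using row and column norms, as in the noncommutative Khintchine inequalities \cite{HP}. The passage from integration by parts to \eqref{grad-intro} follows the strategy of \cite{DM,Melcher}.

Our method does not reach the endpoint $p=1$. In particular, we do not prove that the logarithmic Sobolev inequality, or its reverse form in step three and higher, holds with a constant depending only on $s$ and $\kappa$.

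\section{General setup and notation}\label{setup-sec}

Until Section \ref{quasi-sec}, $\G$ is a connected finite-dimensional real Lie group with identity $\e$. Elements of its Lie algebra $\g$ act as left-invariant vector fields. We are given a subspace $\cH\subset\g$ with an inner product and an orthonormal basis $X_1,\dots,X_n$. For a word $I=(i_1,\dots,i_j)$ of length $|I|=j$ we write
\[
X_I=[X_{i_1},[X_{i_2},\dots,[X_{i_{j-1}},X_{i_j}]\dots]],\qquad X^I=X_{i_1}\cdots X_{i_j}.
\]
Let $\g_j$ be the span of the $X_I$ with $|I|\le j$. We assume H\"ormander's condition $\g_s=\g$, and fix subspaces $V_j$ such that $V_1=\cH$ and $\g_j=\g_{j-1}\oplus V_j$. The projection onto $V_j$ is denoted by $\pi_j$, and $v_j=\pi_jv$. We call $\G$ a \emph{Carnot group} if it is simply connected and $[\cH,V_j]=V_{j+1}$ for all $j$, with $V_{s+1}=0$. Its dilations are then denoted by $\Delta_r$.

\begin{definition}\label{kappa-def}
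\emph{Popp's inner product} on $\g$ (see \cite[Chapter 10]{Montgomery}) makes the $V_j$ mutually orthogonal, and gives $V_j$ the quotient norm induced by the surjection $\vartheta\mapsto\pi_j\sum_{|I|=j}\vartheta_IX_I$ from the Hilbert tensor product $\cH^{\otimes j}$. Equivalently,
\begin{equation}\label{popp}
\sum_{|I|=j}\langle X_I,v\rangle^2=|v|^2,\qquad v\in V_j.
\end{equation}
Using this inner product, we define $\kappa$ by \eqref{kappa}.
\end{definition}

A constant said to depend on $s$ and $\kappa$ will depend only on upper bounds for them, and $C_s$ denotes a constant depending only on $s$. We will often expand a commutator as
\begin{equation}\label{dynkin}
X_I=\sum_\sigma\pm X^{\sigma I},\qquad |I|=j,
\end{equation}
where the sum is over $2^{j-1}$ permutations, and the permutations and signs depend only on $j$.

\begin{lemma}\label{sigma-lemma}
Let $S_1=\pi_1$, $S_{j+1}=\sum_iA_iS_jA_i^*$ and $S=S_1+\dots+S_s$. Then $\|S^{-1}\|\le C(s,\kappa)$. Moreover, there are linear maps $\Theta_j:\g\to\cH^{\otimes j}$ of norm at most $C(s,\kappa)$ such that, as differential operators,
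\begin{equation}\label{theta}
v=\sum_{j=1}^s\sum_{|I|=j}(\Theta_jv)_I\,X^I,\qquad v\in\g.
\end{equation}
\end{lemma}

\begin{proof}
We have $S_jv=\sum_{|I|=j}\langle X_I,v\rangle X_I$ and $\|S_j\|\le\kappa^{j-1}$. The seminorm $\langle S_jv,v\rangle^{1/2}$ vanishes on $V_l$ for $l>j$ and equals $|v|$ on $V_j$. Hence
\[
|v_j|\le\langle S_jv,v\rangle^{1/2}+\kappa^{(j-1)/2}\sum_{l<j}|v_l|,
\]
and induction on $j$ bounds $S^{-1}$. For \eqref{theta}, write $v=\sum_{|I|\le s}\langle X_I,S^{-1}v\rangle X_I$ and use \eqref{dynkin}.
\end{proof}

\begin{lemma}\label{ricci-lemma}
Let $\G$ be a Carnot group, and let $K\ge0$ be the least constant for which the left-invariant Riemannian metric given by Popp's inner product has $\Ric\ge-K$. Then
\[
\kappa\le2K+4^s,\qquad K\le(1+4\kappa)^s.
\]
\end{lemma}

\begin{proof}
By \eqref{popp} and the grading, we have $S=\Id$ and $\sum_iA_iA_i^*=\Id-\pi_1$. The first identity allows us to compute traces using the family $(X_I)_{|I|\le s}$ in place of an orthonormal basis. So the formula for the Ricci curvature of a nilpotent group \cite[7.38]{Besse} reads
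\begin{equation}\label{ricci}
\Ric(v,v)=\frac14\sum_I|(\ad X_I)^*v|^2-\frac12\sum_I|(\ad X_I)v|^2.
\end{equation}
Applying \eqref{dynkin} in the adjoint representation, we find that
\[
\sum_{|I|=j}|(\ad X_I)^*v|^2\le4^{j-1}|v|^2,\qquad\sum_{|I|=j}|(\ad X_I)v|^2\le4^{j-1}\kappa^j|v|^2.
\]
Both claims follow, since the last sum in \eqref{ricci} is at least $\sum_i|A_iv|^2$.
\end{proof}

\begin{example}\label{basic-examples}
The value of $\kappa$ for a product of groups is its maximum over the factors. On a Carnot group, taking traces gives $\kappa\le\dim[\g,\g]$, but this is often very wasteful. For instance, on an H-type group with $m$-dimensional center we have $\sum_iA_i^*A_i=\frac mn\pi_1$ and $m<n$, so $\kappa=1$.
\end{example}

\begin{example}\label{graph-example}
Let $s\ge2$ and fix a graph of maximal degree $k\ge1$. Consider the nilpotent Lie algebra of step $s$ with one orthonormal generator for each vertex, subject only to the relations $[X_i,X_{i'}]=0$ for non-adjacent vertices. It is the orthogonal sum of components $\g_\beta$, where the multi-index $\beta$ counts the occurrences of each generator. Each $A_i^*A_i$ preserves $\g_\beta$, has norm at most $1$, and vanishes on $\g_\beta$ unless $i$ is adjacent to a vertex occurring in $\beta$. Since $|[X_i,X_{i'}]|^2=\frac12$ for adjacent vertices, we get $k/2\le\kappa\le sk$, whatever the size of the graph.
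\end{example}

We write $\nabla_\g f$ for the full left-invariant gradient, so that $vf=\langle\nabla_\g f,v\rangle$. The horizontal gradient is $\nabla f=\pi_1\nabla_\g f$, and $\nabla^jf=(X^If)_{|I|=j}\in\cH^{\otimes j}$. Lipschitz functions and the Wasserstein distances $W_q$ are defined using the Carnot--Carath\'eodory distance $d$. The Hellinger and Hellinger--Kantorovich distances $\mathsf{He}_2$ and $\mathsf{HK}_\alpha$ are normalized as in \cite{BE}, and $\Ent(\nu\mid\mu)$ is the relative entropy.

Let $B$ be a standard Brownian motion in $\cH$, and let $g_t$ solve $\d g_t=\sum_iX_i(g_t)\circ\d B^i_t$ with $g_0=\e$. Its law $\mu_t$ is the heat kernel measure, and $P_tf(x)=\E f(xg_t)$ is the semigroup generated by $L=\frac12\sum_iX_i^2$.

\section{Wiener chaos and integration by parts}\label{chaos-sec}

\subsection{Multipliers and basic properties}

In this section we work on the time interval $[0,1]$; see \cite{Nualart} for background. For a Hilbert space $E$ and $F\in L^2(\Omega;E)$ with chaos expansion $F=\sum_mF_m$, set
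\[
\|F\|_\lambda^2=\sum_{m\ge0}\lambda^{2m}\,\E|F_m|^2=\|\lambda^{\cN}F\|_{L^2}^2,\qquad\lambda\ge1,
\]
where $\cN$ is the number operator. Let $\cS(E)$ be the space on which all these norms are finite; it is the test space of \cite{PT}. Let $\mathbf H=L^2([0,1];\cH)$, let $D$ be the Malliavin derivative, and let $D^*$ be the Skorokhod integral. Then
\begin{equation}\label{nelson}
\|F\|_{L^q}\le\|F\|_{\sqrt{q-1}}\quad(q\ge2),\qquad\|D^*u\|_\lambda\le\lambda\|u\|_{2\lambda}\quad(u\in\cS(\mathbf H)).
\end{equation}
The first inequality is Nelson's hypercontractivity, which extends to vector-valued functions because the Ornstein--Uhlenbeck semigroup is positivity preserving. The second holds because $D^*$ maps the $m$th chaos into the next one with norm at most $\sqrt{m+1}\le2^m$.

\begin{notation}
For a linear map $R:\cS(E)\to\cS(E')$ and $a>0$, we write $R=O(a)$ if for every $\lambda\ge1$ there are $\lambda'\ge\lambda$ and $C$, \emph{depending only on $\lambda,s,\kappa$}, such that
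\[
\|RF\|_\lambda\le Ca\|F\|_{\lambda'},\qquad F\in\cS(E).
\]
A random matrix is identified with the operator of multiplication by it.
\end{notation}

Clearly $O(a)O(b)=O(ab)$. As our norms are Hilbert norms, tensoring $R$ with the identity of another Hilbert space does not change these bounds. We stress that $F$ may depend on the whole Brownian path.

The space $L^2(\Omega)$ is the tensor product of the spaces generated by the increments of $B$ inside and outside a given interval. We say that $R$ is \emph{supported} in the interval if it acts as the identity on the second factor. This is the case for a random matrix depending only on the increments in that interval. For disjoint intervals, the loss from $\lambda'$ to $\lambda$ is incurred only once:

\begin{lemma}\label{disjoint}
Let $\lambda'\ge\lambda$. If $R_1,\dots,R_m$ are supported in non-overlapping intervals and satisfy $\|R_lF\|_\lambda\le c_l\|F\|_{\lambda'}$ for all $F$, then
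\[
\|R_m\cdots R_1F\|_\lambda\le c_1\cdots c_m\|F\|_{\lambda'}.
\]
\end{lemma}

\begin{proof}
Write $\cN=\cN_0+\cN_1+\dots+\cN_m$, where $\cN_l$ is the number operator of the $l$th interval and $\cN_0$ is that of the remaining times. The operator $\tilde R_l=\lambda^{\cN_l}R_l(\lambda')^{-\cN_l}$ has $L^2$ norm at most $c_l$ on functionals of the $l$th interval. Hence it has the same bound on the whole tensor product. Since $\cN_k$ commutes with $R_l$ for $k\ne l$, we have $\lambda^{\cN}R_m\cdots R_1(\lambda')^{-\cN}=(\lambda/\lambda')^{\cN_0}\tilde R_m\cdots\tilde R_1$.
\end{proof}

A family $r=(r_{i_1\dots i_k})$ of operators on $\g$ can be arranged as a block matrix in $2^k$ ways, by letting some of the indices label the columns and the others the rows. Let $[r]$ be the largest of the resulting operator norms. Thus
\[
[(A_i)]=[(A_i^*)]=\sqrt\kappa .
\]
This norm is unchanged when the indices are permuted. It also satisfies $[(r_Ir'_{I'})]\le[r][r']$, since each block matrix for the product family is a composition of block matrices for $r$ and $r'$, each tensored with an identity.

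\begin{lemma}\label{product}
Let $r=(r_{i_1\dots i_k}(t_1,\dots,t_k))$ be a symmetric kernel with values in the operators on $\g$, and let $\mathbf I_k(r)$ be its multiple Wiener--It\^o integral. Then
\[
\|\mathbf I_k(r)F\|_\lambda\le3(2\lambda)^k\sqrt{k!}\;\big\|[r]\big\|_{L^2([0,1]^k)}\,\|F\|_{4\lambda},\qquad F\in\cS(\g).
\]
\end{lemma}

\begin{proof}
Write $F_m=\mathbf I_m(f)$ with $f$ symmetric, so that $\E|F_m|^2=m!\|f\|^2$. The product formula gives
\[
\mathbf I_k(r)F_m=\sum_{l\le k\wedge m}l!\binom kl\binom ml\,\mathbf I_{k+m-2l}(r\otimes_lf).
\]
For fixed times, the contraction of $l$ indices is the action of one of our block matrices. So the Cauchy--Schwarz inequality in the contracted times gives $\|r\otimes_lf\|\le\|[r]\|_{L^2}\|f\|$. Moreover,
\[
\frac{l!^2\binom kl^2\binom ml^2(k+m-2l)!}{k!\,m!}=\binom kl\binom ml\binom{k+m-2l}{k-l}\le4^{k+m-l}.
\]
Summing over $l$, we obtain $\|\mathbf I_k(r)F_m\|_\lambda\le2(2\lambda)^{k+m}\sqrt{k!}\,\|[r]\|_{L^2}\|F_m\|_{L^2}$. It remains to sum over $m$, using $\sum_m(2\lambda)^m\|F_m\|_{L^2}\le\sqrt{4/3}\,\|F\|_{4\lambda}$.
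\end{proof}

For $0\le a\le b\le1$, let
\[
J_{a,b}=\Ad(g_a^{-1}g_b),\qquad\alpha_{a,b}=\sum_i(B^i_b-B^i_a)A_i.
\]
We have the cocycle property $J_{a,c}=J_{a,b}J_{b,c}$.

\begin{lemma}\label{J-lemma}
Let $\tau=b-a$. Then $J_{a,b}$, $J_{a,b}^{-1}$ and $J_{a,b}^*$ are $O(1)$, while $\alpha_{a,b}$ and $\alpha_{a,b}^*$ are $O(\sqrt\tau)$. Furthermore,
\[
J_{a,b}=\Id+\alpha_{a,b}+O(\tau).
\]
\end{lemma}

\begin{proof}
The bounds on $\alpha_{a,b}$ and its adjoint are the case $k=1$ of Lemma \ref{product}. Next, $\d J_{a,t}=J_{a,t}(\sum_iA_i\,\d B^i_t+Z\,\d t)$, where $Z=\frac12\sum_iA_i^2$ has norm at most $\kappa/2$. Iterating Duhamel's formula shows that the $k$th chaos of $J_{a,b}$ is the iterated It\^o integral of
\begin{equation}\label{J-kernel}
e^{(t_1-a)Z}A_{i_1}e^{(t_2-t_1)Z}\cdots A_{i_k}e^{(b-t_k)Z},\qquad a<t_1<\dots<t_k<b.
\end{equation}
The corresponding symmetric kernel satisfies $[r]\le e^{\kappa/2}\kappa^{k/2}/k!$ on $[a,b]^k$. By Lemma \ref{product}, this chaos has norm at most $3e^{\kappa/2}(2\lambda\sqrt{\kappa\tau})^k/\sqrt{k!}$ from $\|\cdot\|_{4\lambda}$ to $\|\cdot\|_\lambda$. The sum over $k\ge2$ is therefore $O(\tau)$. The terms $k=0$ and $k=1$ differ from $\Id$ and $\alpha_{a,b}$ by $O(\tau)$, since $\|e^{tZ}-\Id\|\le e^{\kappa t/2}-1$. The inverse and the adjoint have expansions of the same form, with the factors in reverse order and with $-A_i$ or $A_i^*$ in place of $A_i$.
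\end{proof}

\subsection{A right inverse for the Malliavin derivative}

For $u\in\cS(\mathbf H)$, set
\[
\cA_au=\int_a^1J_{a,t}u_t\,\d t.
\]
Then $\cA_a=O(1)$ by Lemma \ref{J-lemma}, and $\cA_au=J_{a,b}\cA_bu$ whenever $u$ vanishes on $[a,b]$. The usual formula for the Malliavin derivative of the solution of a stochastic differential equation takes the form
\begin{equation}\label{chain}
\langle D(f(g_1)),u\rangle_{\mathbf H}=\langle\nabla_\g f(g_1),J_{0,1}^{-1}\cA_0u\rangle,\qquad f\in C_c^\infty(\G).
\end{equation}
By a \emph{control on $[a,b]$} we mean a linear map $U:\cS(\g)\to\cS(\mathbf H)$, supported in $[a,b]$, such that $(UF)_t=0$ for $t\notin[a,b]$.

\begin{lemma}\label{approx}
There is an exponent $M=M(s)$ such that on every interval $[a,a+\tau]\subset[0,1]$ there is a control $U$ with
\[
U=O(\tau^{-M}),\qquad\cA_aU=\Id+O(\sqrt\tau).
\]
\end{lemma}

\begin{proof}
We show by induction on $j\le s$ that every such interval carries a control $U=O(\tau^{-M_j})$ with $\cA_aU=S_j+O(\sqrt\tau)$. Summing over $j$ and composing on the right with $S^{-1}$ then proves the lemma, thanks to Lemma \ref{sigma-lemma}.

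For $j=1$, take $(UF)_t=\tau^{-1}\pi_1F$ on the interval, and use $J_{a,t}=\Id+O(\sqrt\tau)$.

Suppose the claim holds for $j$. Let $N=\lceil1/\tau\rceil$, $h=\tau/(2N)$ and $t_k=a+kh$ for $0\le k\le N$. Write $\alpha_k=\alpha_{t_{k-1},t_k}$. By the product formula,
\[
\frac1{Nh}\sum_{k=1}^N\alpha_kS_j\alpha_k^*=S_{j+1}+\mathbf I_2(r),
\]
where $r$ vanishes outside $N$ squares of side $h$ and satisfies $[r]\le\kappa^j/(Nh)$. So $\|[r]\|_{L^2}\le\kappa^jN^{-1/2}$, and $\mathbf I_2(r)=O(\sqrt\tau)$ by Lemma \ref{product}. On the other hand, Lemma \ref{J-lemma} gives
\[
J_{a,t_k}-J_{a,t_{k-1}}=\big(\Id+O(\sqrt\tau)\big)\big(\alpha_k+O(h)\big)=\alpha_k+O(\sqrt{\tau h}).
\]
Since $\alpha_k^*=O(\sqrt h)$, we conclude that
\begin{equation}\label{quad-var}
\frac1{Nh}\sum_{k=1}^N(J_{a,t_k}S_j-J_{a,t_{k-1}}S_j)\,\alpha_k^*=S_{j+1}+O(\sqrt\tau).
\end{equation}

Now apply the induction hypothesis on $[t_k,t_k+\tau h]\subset[a,a+\tau]$. It provides controls $U_k=O((\tau h)^{-M_j})$ such that
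\[
\cA_aU_k=J_{a,t_k}\cA_{t_k}U_k=J_{a,t_k}S_j+O(\sqrt{\tau h}).
\]
Define
\[
U=\frac1{Nh}\sum_{k=1}^N(U_k-U_{k-1})\,\alpha_k^*.
\]
This is a control on $[a,a+\tau]$, and $\cA_aU$ differs from the left side of \eqref{quad-var} by $O(h^{-1}\sqrt{\tau h}\sqrt h)=O(\sqrt\tau)$. Finally, $U=O(h^{-1/2}(\tau h)^{-M_j})$ and $h\ge\tau^2/4$, so we may take $M_{j+1}=3M_j+1$.
\end{proof}

\begin{proposition}\label{inverse}
There is a linear map $\mathcal U:\cS(\g)\to\cS(\mathbf H)$ with $\mathcal U=O(1)$ and $\cA_0\,\mathcal U=\Id$.
\end{proposition}

\begin{proof}
Let $a_m=1-2^{-m}$ for $m\ge0$, and let $U_m$ be the control on $[a_m,a_{m+1}]$ given by Lemma \ref{approx}. Set
\[
R_m=J_{a_m,a_{m+1}}^{-1}(\Id-\cA_{a_m}U_m),\qquad T_0=\Id,\qquad T_m=R_{m-1}\cdots R_0.
\]
Then $R_m$ is supported in $[a_m,a_{m+1}]$ and $R_m=O(2^{-m/2})$. By Lemma \ref{disjoint}, for each $\lambda$ there are $\lambda'$ and $C$, depending only on $\lambda,s,\kappa$, such that
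\[
\|T_mF\|_\lambda\le C^m2^{-m(m-1)/4}\|F\|_{\lambda'},\qquad m\ge0.
\]
As $U_m=O(2^{mM})$, the series $\mathcal U=\sum_mU_mT_m$ converges and is $O(1)$. By the definition of $R_m$,
\[
\cA_0U_mT_m=J_{0,a_m}\cA_{a_m}U_mT_m=J_{0,a_m}T_m-J_{0,a_{m+1}}T_{m+1}.
\]
The sum over $m$ telescopes to $\Id$, because $J_{0,a_m}T_mF\to0$.
\end{proof}

\begin{corollary}\label{ibp}
There is a linear map $\Lambda:\cS(\g)\to\cS(\mathbb R)$ with $\Lambda=O(1)$ such that
\[
\E\langle\nabla_\g f(g_1),F\rangle=\E[f(g_1)\,\Lambda F],\qquad f\in C_c^\infty(\G),\quad F\in\cS(\g).
\]
\end{corollary}

\begin{proof}
Take $\Lambda=D^*\,\mathcal U\,J_{0,1}$, and use \eqref{chain} and \eqref{nelson}.
\end{proof}

\section{Curvature and transportation inequalities}\label{transport-sec}

\subsection{Functional inequalities}

Corollary \ref{ibp} allows us to trade vertical derivatives for horizontal ones at a cost that does not involve the dimension.

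\begin{theorem}\label{main}
Let $1<p<\infty$. There is a constant $C=C(p,s,\kappa)$ such that for all $f\in\lip_b(\G)$ and $0<t\le1$,
\begin{equation}\label{GB}
\Big(\sum_{j=1}^st^{j-1}|\pi_j\nabla_\g P_tf|^2\Big)^{1/2}\le C\,(P_t|\nabla f|^p)^{1/p}.\tag{GB}
\end{equation}
In particular, \eqref{grad-intro} holds. If $\G$ is a Carnot group, the same is true for all $t>0$.
\end{theorem}

\begin{proof}
By left invariance we may work at $\e$. Suppose first that $t=1$ and $f\in C_c^\infty(\G)$. For $v\in\g$, we differentiate $\E f(\exp(\varepsilon v)g_1)$ at $\varepsilon=0$ and use \eqref{theta} to get
\[
vP_1f(\e)=\E\langle\nabla_\g f(g_1),J_{0,1}^{-1}v\rangle=\sum_{j=1}^s\E\langle\nabla^jf(g_1),\Theta_jJ_{0,1}^{-1}v\rangle.
\]
Let $j\ge2$ and $F\in\cS(\cH^{\otimes j})$. Applying Corollary \ref{ibp} to each function $X^If$ with $|I|=j-1$ and summing, we find
\[
\E\langle\nabla^jf(g_1),F\rangle=\E\langle\nabla^{j-1}f(g_1),(\Lambda\otimes\Id)F\rangle,
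\]
where $\Lambda$ acts on the first tensor factor, and $\Lambda\otimes\Id=O(1)$. Using this identity $j-1$ times in the $j$th term, we arrive at
\[
vP_1f(\e)=\E\langle\nabla f(g_1),Y_v\rangle
\]
for some $Y_v\in\cS(\cH)$ with $\|Y_v\|_\lambda\le C(\lambda,s,\kappa)|v|$ for every $\lambda$. Now \eqref{nelson} and H\"older's inequality give \eqref{GB}.

For general $t$, we replace $X_i$ by $\sqrt t\,X_i$ and keep the subspaces $V_j$. This turns $P_1$ into $P_t$, and Popp's norm into $(\sum_jt^{-j}|v_j|^2)^{1/2}$. Under the isometry $v\mapsto\sum_jt^{-j/2}v_j$ onto $\g$ with its original norm, the operator $\sqrt t\,A_i$ becomes
\[
\sum_{l\le j+1}t^{(j+1-l)/2}\,\pi_lA_i\pi_j.
\]
So the new value of $\kappa$ is at most $s^4\kappa$ when $t\le1$. On a Carnot group only the terms with $l=j+1$ occur, and $\kappa$ is unchanged for every $t$. The inequality at time $1$ for the new structure is precisely \eqref{GB}.

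Finally, let $f\in\lip_b(\G)$. By cutting off and averaging over left translates, we obtain $f_k\in C_c^\infty(\G)$ such that $f_k\to f$ and $\nabla f_k\to\nabla f$ boundedly and almost everywhere. By H\"ormander's theorem, $\mu_t$ has a density and $P_tf_k\to P_tf$ locally in $C^1$. Hence \eqref{GB} passes to the limit.
\end{proof}

The following consequences are obtained by known arguments, which we recall in order to keep track of the constants.

\begin{corollary}\label{consequences}
Let $0<t\le1$, or let $t>0$ be arbitrary if $\G$ is a Carnot group. For each $1<q<\infty$, the contraction \eqref{W-intro} holds with a constant depending only on $q,s,\kappa$. Moreover, let $C=C(2,s,\kappa)$. Then for all $f\in\lip_b(\G)$ and all probability measures $\nu_0,\nu_1,\nu$, we have
\begin{gather}
\frac t{C^2}|\nabla P_tf|^2\le P_t(f^2)-(P_tf)^2\le C^2t\,P_t|\nabla f|^2,\label{PI}\tag{PI}\\
\mathsf{He}_2(\nu_0P_t,\nu_1P_t)^2\le\mathsf{HK}_{4t/C^2}(\nu_0,\nu_1)^2\le\frac{C^2}{4t}W_2(\nu_0,\nu_1)^2,\label{HKC}\tag{HKC}\\
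\Ent(\nu_0P_t\mid\nu_1P_t)\le\frac{C^2}{2t}W_2(\nu_0,\nu_1)^2,\label{ECI}\tag{ECI}\\
W_2(\nu,\mu_t)^2\le2C^2t\,\Ent(\nu\mid\mu_t).\label{TI}\tag{TI}
\end{gather}
\end{corollary}

\begin{proof}
By Kuwada's duality theorem \cite{Kuwada}, \eqref{grad-intro} and \eqref{W-intro} are equivalent with the same constant. Next, for smooth $\phi$, It\^o's formula gives
\begin{equation}\label{interpolation}
\partial_rP_r\big(\phi(P_{t-r}f)\big)=\tfrac12P_r\big(\phi''(P_{t-r}f)\,|\nabla P_{t-r}f|^2\big).
\end{equation}
When $\phi(y)=y^2$, the right side lies between $C^{-2}|\nabla P_tf|^2$ and $C^2P_t|\nabla f|^2$. This proves \eqref{PI}, whose first half is equivalent to \eqref{HKC} by \cite[Theorem 3.7]{BE}.

For \eqref{ECI} we follow \cite{RW}. Suppose $\inf f>0$, and let $\gamma:[0,t]\to\G$ be a minimizing geodesic of constant speed from $y$ to $x$. Writing $b_r^2=P_r|\nabla\ln P_{t-r}f|^2(\gamma_r)$, we have
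\begin{equation}\label{log-harnack}
\frac{\d}{\d r}P_r(\ln P_{t-r}f)(\gamma_r)\le-\frac{b_r^2}2+Cb_r\frac{d(x,y)}t\le\frac{C^2d(x,y)^2}{2t^2}.
\end{equation}
Thus $P_t\ln f(x)\le\ln P_tf(y)+C^2d(x,y)^2/(2t)$. By the variational formula for the entropy, this is \eqref{ECI} for point masses. The general case follows from the joint convexity of the entropy.

Lastly, the groups $\G^N$ have the same $s$ and $\kappa$ as $\G$. If $F$ is bounded and $1$-Lipschitz on $\G^N$, the martingale $P_{t-r}F(g_r)$ on that group therefore has quadratic variation at most $C^2t$. Hence $F$ exceeds its mean by $a$ with $\mu_t^{\otimes N}$-probability at most $e^{-a^2/(2C^2t)}$. By Gozlan's theorem \cite{Gozlan}, Gaussian concentration at this rate for all $N$ implies \eqref{TI}.
\end{proof}

\subsection{The converse on Carnot groups}

\begin{theorem}\label{equivalence}
Consider any family of Carnot groups of step at most $s$. The following are equivalent, where in each statement the constant is required to be the same for the whole family.
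\begin{enumerate}
\item\label{i-ric} Popp's metric satisfies $\Ric\ge-K$.
\item\label{i-Wq} For each $1<q<\infty$, the Wasserstein contraction \eqref{W-intro} holds for all $t>0$, with a constant depending on $q$.
\item\label{i-W2} The Wasserstein contraction \eqref{W-intro} holds for $q=2$ and all $t>0$.
\item\label{i-T} The heat kernel measure satisfies $W_2(\nu,\mu_1)^2\le2c\Ent(\nu\mid\mu_1)$ for all probability measures $\nu$.
\item\label{i-P} The heat kernel measure satisfies
\begin{equation}\label{poincare}
\Var_{\mu_1}(f)\le c\int|\nabla f|^2\,\d\mu_1,\qquad f\in C_c^\infty(\G).
\end{equation}
\end{enumerate}
\end{theorem}

The implication that remains to be understood is contained in the next lemma.

\begin{lemma}\label{necessity}
If a Carnot group satisfies \eqref{poincare}, then $\kappa\le C_sc^{s+1}$.
\end{lemma}

\begin{proof}
Identify $\G$ with $\g$ by the exponential map, and give the coordinates on $V_j$ degree $j$. By truncation, \eqref{poincare} holds for polynomials. Linear functions of $x_1$ show that $c\ge1$.

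Fix $j<s$, a vector $v=\sum_{|I|=j}\vartheta_IX_I\in V_j$, and a tensor $T=\sum_iX_i\otimes w_i\in\cH\otimes V_{j+1}$. We will prove
\begin{equation}\label{dual-bound}
\Big|\sum_i\langle w_i,A_iv\rangle\Big|\le C_sc^{(j+2)/2}\,|T|\,|\vartheta|.
\end{equation}
Optimizing over $T$ and $\vartheta$ then gives $\sum_i|A_iv|^2\le C_sc^{j+2}|v|^2$. This suffices, since $\sum_iA_i^*A_i$ preserves the layers and $\sum_iA_iA_i^*\le\Id$.

Let $\ell_w(x)=\langle x,w\rangle$ and $\varphi=\sum_i\ell_{X_i}\ell_{w_i}$. This polynomial is homogeneous of degree $j+2$. For $w\in V_{j+1}$ and $|I|=j+1$, the Baker--Campbell--Hausdorff formula expresses the constant $X^I\ell_w$ as a linear combination of the numbers $\langle X_{\sigma I},w\rangle$, over permutations $\sigma$, with universal coefficients. So $|\nabla^{j+1}\ell_w|\le C_s|w|$ by \eqref{popp}, and the Leibniz rule gives
\begin{equation}\label{top-derivative}
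|\nabla^{j+2}\varphi|\le C_s|T|.
\end{equation}
We also have $[L,v]=\frac12\sum_i\big(X_i(A_iv)+(A_iv)X_i\big)$. At the origin of exponential coordinates, a symmetrized product of two left-invariant fields is the corresponding second partial derivative. Hence
\begin{equation}\label{commutator}
[L,v]\varphi(\e)=\sum_i\langle w_i,A_iv\rangle.
\end{equation}

The map $f\mapsto\E f(g_1\,\cdot)$ on polynomials is the identity plus a map that lowers the degree. So there is a polynomial $f$, of degree at most $j+2$, with $\E f(g_1x)=\varphi(x)$. For every left-invariant differential operator $\mathsf D$ we then have
\begin{equation}\label{moments}
\E\,\mathsf Df(g_1)=\mathsf D\varphi(\e).
\end{equation}
In particular, $\nabla^lf$ has mean zero for $0\le l<j+2$, while $\nabla^{j+2}f=\nabla^{j+2}\varphi$. Applying \eqref{poincare} $j+2$ times, componentwise, and then \eqref{top-derivative}, we obtain
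\begin{equation}\label{f-bound}
\E f(g_1)^2\le C_sc^{j+2}|T|^2.
\end{equation}

On the other hand, iterating It\^o's formula as in \cite{VK} shows that the $j$th chaos of $f(g_1)$ is the iterated integral of
\begin{equation}\label{VK-kernel}
\Phi_I(t_1,\dots,t_j)=P_{t_1}X_{i_1}P_{t_2-t_1}\cdots X_{i_j}P_{1-t_j}f(\e)
\end{equation}
over the simplex $0\le t_1\le\dots\le t_j\le1$. Thus $\|\Phi\|_{L^2}^2\le\E f(g_1)^2$. On polynomials, $P_t=\sum_lt^lL^l/l!$, and $L$ lowers the degree by two. Consequently $\Phi$ is an \emph{affine} function of $(t_1,\dots,t_j)$ with values in $\cH^{\otimes j}$. Equivalence of norms on scalar affine functions, summed over $I$, yields
\[
\Big|\frac{\d}{\d t}\Phi(t,\dots,t)\Big|\le C_s\|\Phi\|_{L^2}.
\]
By \eqref{dynkin} we can write $v=\sum_{|I|=j}\theta_IX^I$ with $|\theta|\le2^{j-1}|\vartheta|$. Then $\langle\theta,\Phi(t,\dots,t)\rangle=P_tvP_{1-t}f(\e)$. The derivative of this function at $t=1$ is $P_1[L,v]f(\e)$, which equals $[L,v]\varphi(\e)$ by \eqref{moments}. Combining this with \eqref{commutator} and \eqref{f-bound} proves \eqref{dual-bound}.
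\end{proof}

\begin{proof}[Proof of Theorem \ref{equivalence}]
(\ref{i-ric}) $\implies$ (\ref{i-Wq}) and (\ref{i-T}): Use Lemma \ref{ricci-lemma} and Corollary \ref{consequences}. Clearly (\ref{i-Wq}) implies (\ref{i-W2}).

(\ref{i-W2}) $\implies$ (\ref{i-P}): Kuwada's duality gives \eqref{grad-intro} with $p=2$, and \eqref{interpolation} then gives \eqref{poincare}.

(\ref{i-T}) $\implies$ (\ref{i-P}): This is the usual linearization; see \cite{BGL}. Set $F^\sharp(x)=\inf_y\{F(y)+d(x,y)^2/(2c)\}$. The dual form of (\ref{i-T}) is $\ln\int e^{F^\sharp}\d\mu_1\le\int F\,\d\mu_1$. For $f\in C_c^\infty(\G)$ we have $(\varepsilon f)^\sharp=\varepsilon f-\frac12c\varepsilon^2|\nabla f|^2+o(\varepsilon^2)$ uniformly, and the terms of order $\varepsilon^2$ give \eqref{poincare}.

(\ref{i-P}) $\implies$ (\ref{i-ric}): Use Lemmas \ref{necessity} and \ref{ricci-lemma}.
\end{proof}

\begin{example}
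The equivalent statements hold for the family of all H-type groups. For the groups of Example \ref{graph-example}, they hold exactly when the degrees of the graphs are bounded. In particular, they fail for the free nilpotent groups of a fixed step $s\ge2$ as the number of generators grows.
\end{example}

\section{Applications to convergence to equilibrium}\label{equilibrium-sec}

On a Carnot group, the non-symmetric Ornstein--Uhlenbeck semigroup is given by
\[
Q_tf(x)=P_{1-e^{-2t}}f(\Delta_{e^{-t}}x),
\]
and it leaves $\mu_1$ invariant. A rate of convergence in Hellinger distance was found in \cite[Section 4.3]{BE}, with a prefactor proportional to the homogeneous dimension. We can now replace the dimension by the curvature, and the Hellinger distance by the entropy.

\begin{theorem}
Let $\G$ be a Carnot group of step $s$ with $\Ric\ge-K$. There is $C=C(s,K)$ such that for all probability measures $\nu$ and all $t>0$,
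\begin{gather*}
W_2(\nu Q_t,\mu_1)\le Ce^{-t}\,W_2(\nu,\mu_1),\\
\Ent(\nu Q_t\mid\mu_1)\le\frac{C^2}{2(e^{2t}-1)}W_2(\nu,\mu_1)^2\le\frac{C^4}{e^{2t}-1}\Ent(\nu\mid\mu_1).
\end{gather*}
\end{theorem}

\begin{proof}
The dilation $\Delta_{e^{-t}}$ multiplies $W_2$ by $e^{-t}$. Apply \eqref{W-intro} and \eqref{ECI}, at time $1-e^{-2t}$, to the dilates of $\nu$ and $\mu_1$. The last inequality is \eqref{TI}.
\end{proof}

\section{Applications to quasi-invariance}\label{quasi-sec}

\subsection{Infinite-dimensional Carnot groups}

As in \cite{BGM,DEM}, the heat kernel measure will live on a Banach Lie group, and the admissible translations will form a smaller group modeled on a Hilbert space.

\begin{definition}
An \emph{infinite-dimensional Carnot group} is specified by a separable graded Banach Lie algebra $\bar\g=\bar V_1\oplus\dots\oplus\bar V_s$ and a Hilbert space $\cH$, continuously embedded in $\bar V_1$, with orthonormal basis $(X_i)_{i\ge1}$. The group $\bar\G$ is $\bar\g$ with the Baker--Campbell--Hausdorff product. Let $g_t^n$ be the Brownian motion driven by $B^1,\dots,B^n$ in the finite-dimensional subgroup generated by $X_1,\dots,X_n$. We require that $g_1^n$ converge to a limit $g_1$ in $L^p(\Omega;\bar\g)$ for every $p<\infty$.
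\end{definition}

We let $\mu_t$ be the law of $\Delta_{\sqrt t}\,g_1$ and set $P_tf(x)=\int f(xy)\,\mu_t(\d y)$. Like its approximations, $\mu_t$ is invariant under inversion.

For $\ell\in\bar V_j^*$, the $j$th chaos of $\ell(g_1^n)$ has the constant kernel $X^I\ell$, by \eqref{VK-kernel}. Together with \eqref{dynkin}, this gives $\sum_{|I|=j}\ell(X_I)^2\le4^{j-1}j!\,\E\ell(g_1)^2$. So $\vartheta\mapsto\sum_I\vartheta_IX_I$ extends to a bounded map from $\cH^{\otimes j}$ to $\bar V_j$. Let $V_j$ be its range, with the quotient norm. By \eqref{dynkin}, the Hilbert space $\g=V_1\oplus\dots\oplus V_s$ is a subalgebra with a continuous bracket. We call the corresponding subgroup $\G_{CM}\subset\bar\G$ the \emph{Cameron--Martin subgroup}.

We define $\kappa\le\infty$ by \eqref{kappa} and $\Ric\ge-\infty$ by \eqref{ricci}. The proof of Lemma \ref{ricci-lemma} shows that $\kappa<\infty$ if and only if $\Ric$ is bounded below.

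\begin{example}\label{infinite-graph}
The Heisenberg-like groups of \cite{BGM,DEM} fit this definition, and have $\kappa<\infty$ by the trace bound in Example \ref{basic-examples}.

For examples with infinite-dimensional layers, take any graph on $\mathbb N$ in Example \ref{graph-example}, and complete the Lie algebra in the norm $\|x\|=\sum_\beta2^{-\sum_ii\beta_i}|x_\beta|$. The weights are multiplicative in $\beta$, so the bracket is continuous. The $\beta$-component of $g_1^n$ is eventually independent of $n$, and its moments are bounded uniformly in $\beta$ and $n$, so $g_1^n$ converges as required. The Ricci curvature is bounded below exactly when the graph has bounded degree.
\end{example}

As test functions we take the class $\mathcal C$ of Fr\'echet smooth functions on $\bar\g$ which, together with each of their derivatives, grow at most polynomially. It is stable under translations, left-invariant derivatives and $P_t$. For $f\in\mathcal C$, the map $\nabla^jf:\bar\G\to\cH^{\otimes j}$ is continuous with polynomial growth. Indeed, a bounded multilinear form $\omega$ on $\bar V_1$ satisfies
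\[
\sum_{|I|=j}\omega(X_{i_1},\dots,X_{i_j})^2=\E\,\omega(\xi_1,\dots,\xi_j)^2,
\]
where the $\xi_l$ are independent copies of $\xi=\sum_iB_1^iX_i$. Similarly, the series defining $Lf(x)$ converges, to $\frac12\E\,\partial_r^2f(x\exp(r\xi))|_{r=0}$.

We have no control over the curvature of the approximating subgroups, so we cannot simply pass to the limit in Theorem \ref{main}. Instead we carry out its proof directly on $\g$.

\begin{proposition}\label{infinite-gradient}
If $\Ric$ is bounded below, then \eqref{GB} holds for all $f\in\mathcal C$ and $t>0$. The Poincar\'e inequality \eqref{poincare} holds on $\mathcal C$, with some finite constant, if and only if $\Ric$ is bounded below.
\end{proposition}

\begin{proof}
Suppose $\kappa<\infty$. Let $J^n_{a,b}$ and $\alpha^n_{a,b}$ be the random operators on $\g$ formed from $A_1,\dots,A_n$. Lemmas \ref{product} and \ref{J-lemma} do not use H\"ormander's condition or the dimension of $\g$, so they hold for these operators uniformly in $n$.

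As $n\to\infty$, the truncated rows and columns formed from $(A_i)$ and $(A_i^*)$ converge strongly. Hence so do the truncations of $Z$ and $Z^*$, and of all the block matrices of \eqref{J-kernel}. By the product formula and dominated convergence, it follows that $J^n_{a,b}$, $(J^n_{a,b})^{-1}$, $\alpha^n_{a,b}$ and $(\alpha^n_{a,b})^*$ converge strongly on $\cS(\g)$. We take the limits as the definitions of the corresponding untruncated operators. They are supported in $[a,b]$ and satisfy the same bounds. Products of uniformly bounded, strongly convergent sequences converge strongly, so the cocycle property and the product formula persist. Since $S=\Id$, the proofs of Lemma \ref{approx} and Proposition \ref{inverse} now apply without change.

For $f\in\mathcal C$ and $u\in\cS(\mathbf H)$, apply \eqref{chain} to $g_1^n$, take expectations and let $n\to\infty$. Since $f(g_1^n)$ and $\nabla_\g f(g_1^n)$ converge in $L^2$, we get
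\[
\E[f(g_1)D^*u]=\E\langle\nabla_\g f(g_1),J_{0,1}^{-1}\cA_0u\rangle.
\]
In the same way, $vP_1f(\e)=\E\langle\nabla_\g f(g_1),J_{0,1}^{-1}v\rangle$ for $v\in\g$. Thus Corollary \ref{ibp} and the first part of the proof of Theorem \ref{main} hold on $\mathcal C$. Translations and dilations give \eqref{GB} at every point and every time.

The integrated form of \eqref{interpolation} holds for the semigroups of $g^n$. It passes to the limit by dominated convergence when $\phi(y)=y^2$, and also when $\phi=\ln$ and $\inf f>0$. The first case, together with \eqref{GB}, gives \eqref{poincare}.

Conversely, suppose \eqref{poincare} holds on $\mathcal C$. In the proof of Lemma \ref{necessity}, take $\vartheta$ finitely supported and take $T=\sum_ah_a\otimes w_a$ to be a finite sum, where $h_a\in\cH$ and $w_a\in V_{j+1}$ represent elements of $\bar V_1^*$ and $\bar V_{j+1}^*$. Then $\varphi$ and $f$ are continuous polynomials, and \eqref{VK-kernel} follows by approximation with $g^n$. The proof yields
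\[
\Big|\sum_a\langle w_a,[h_a,v]\rangle\Big|\le C_sc^{(j+2)/2}|T||\vartheta|.
\]
The admissible $h_a$ and $w_a$ are dense, because the embedding $\g\subset\bar\g$ is injective. By continuity we may therefore take $h_a=X_a$ and $w_a=A_av$ for $a\le m$, and allow any $\vartheta$. Letting $m\to\infty$ shows that $\kappa<\infty$.
\end{proof}

\subsection{The Cameron--Martin theorem}

For $x\in\bar\G$, let $\mu_t^x(A)=\mu_t(x^{-1}A)$ be the left translate of $\mu_t$.

\begin{theorem}\label{CM}
Let $\bar\G$ be an infinite-dimensional Carnot group of step $s$ with $\Ric\ge-K$, and let $t>0$.
\begin{enumerate}
\item If $x\in\G_{CM}$, then $\mu_t^x$ and $\mu_t$ are equivalent, and
\begin{equation}\label{CM-entropy}
\Ent(\mu_t^x\mid\mu_t)\le C(s,K)\sum_{j=1}^s\frac{|x_j|^2}{t^j}.
\end{equation}
\item If $x\notin\G_{CM}$, then $\mu_t^x$ and $\mu_t$ are mutually singular.
\end{enumerate}
The same statements hold for right translations.
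\end{theorem}

\begin{proof}
By inversion and dilation, it suffices to consider left translations and $t=1$.

Let $x=\exp v$ with $v\in\g$. Let $f=e^F$, where $F$ is a smooth function, bounded with all its derivatives, of finitely many continuous linear functionals on $\bar\g$. By \eqref{interpolation}, the function $(r,a)\mapsto P_r(\ln P_{1-r}f)(\exp av)$ is continuously differentiable. We argue as in \eqref{log-harnack}, but along the path $\gamma_r=\exp((2r-1)^+v)$, which need not be horizontal. For $r<\frac12$ the path is stationary and the derivative is nonpositive. For $r>\frac12$, \eqref{GB} controls every layer of the gradient, and so
\[
\frac{\d}{\d r}P_r(\ln P_{1-r}f)(\gamma_r)\le-\frac{b_r^2}2+2^{(s+1)/2}C|v|\,b_r\le2^sC^2|v|^2.
\]
Integrating, we get
\[
\int F\,\d\mu_1^x\le\ln\int e^F\,\d\mu_1+2^{s-1}C^2|v|^2.
\]
Every bounded Borel function is a bounded limit of such $F$, almost everywhere with respect to $\mu_1+\mu_1^x$. So the variational formula gives \eqref{CM-entropy}, and in particular $\mu_1^x\ll\mu_1$. Applying this to $x^{-1}$ gives equivalence.

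Now suppose $x\notin\G_{CM}$, and let $j$ be the least index with $x_j\notin V_j$. Put $y=x_1+\dots+x_{j-1}\in\G_{CM}$ and $z=xy^{-1}$. By the first part, $\mu_1^x$ is equivalent to $\mu_1^z$. We have $z_l=0$ for $l<j$ and $z_j=x_j$, so left translation by $z$ simply adds $x_j$ to the $j$th component.

Let $\ell\in\bar V_j^*$, and let $w\in V_j$ represent its restriction to $V_j$. We claim that
\begin{equation}\label{linear-variance}
\Var_{\mu_1}(\ell)\le C(s,K)|w|^2.
\end{equation}
Indeed, in exponential coordinates we have $v\ell(g)=\ell\big(\frac{\ad g}{1-e^{-\ad g}}v\big)$. By nilpotency, the operator in this formula equals $\Psi(\Ad g)$ for a polynomial $\Psi$ depending only on $s$. Thus $\nabla\ell(g_1^n)=\pi_1\Psi((J_{0,1}^n)^*)w$, whose $L^2$ norm is at most $C(s,K)|w|$ by Lemma \ref{J-lemma}. Letting $n\to\infty$ and using the Poincar\'e inequality proves \eqref{linear-variance}.

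Since $x_j\notin V_j$, there are functionals $\ell_m$ with $|w_m|\le1$ and $\ell_m(x_j)\to\infty$. Otherwise, the Riesz representation theorem would produce an element of $V_j$ on which every $\ell\in\bar V_j^*$ takes the same value as on $x_j$. The variances of $\ell_m$ under $\mu_1$ and $\mu_1^z$ remain bounded, while the means differ by $\ell_m(x_j)$. By Chebyshev's inequality, the two measures are mutually singular.
\end{proof}

\subsection{The free group of step two}

We end by showing that the curvature hypothesis cannot be dropped from Theorem \ref{CM}. In the following example the brackets generate every direction, but the endpoint of the Brownian motion retains enough information to locate its starting point.

\begin{proposition}\label{free}
Let $\bar\G$ be the group of Example \ref{infinite-graph} for the complete graph on $\mathbb N$, with $s=2$. Then $\mu_1$ is singular to its left translate by $\exp X_1$.
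\end{proposition}

\begin{proof}
There are continuous polynomials $x^i$ and $z^{ij}$, $i<j$, whose values at the endpoint of a horizontal path $y$ issued from $\e$ are $\int\d y^i$ and $\int y^i\,\d y^j$. Let $\varepsilon\in\{0,1\}$ and $Y^i_t=\varepsilon\delta_{i1}+B^i_t$. At the point $\exp(\varepsilon X_1)g_1$, we have $x^i=Y^i_1$ and $z^{ij}=\int_0^1Y^i_t\,\d B^j_t$. Define Borel functions on $\bar\G$ by $m_0^i=x^i$ and
\[
m_{k+1}^i=(k+1)\lim_{N\to\infty}\frac1N\sum_{i<j\le N}z^{ij}m_k^j,
\]
with the value $0$ where there is no finite limit. We claim that, almost surely,
\[
m_k^i=\varepsilon\delta_{i1}+\int_0^1(1-t)^k\,\d B^i_t.
\]
This is clear for $k=0$. If it holds for $k$, then conditionally on $B^i$ the summands are independent and identically distributed, with mean $\int_0^1Y^i_t(1-t)^k\,\d t$. The law of large numbers and an integration by parts give the claim for $k+1$. It follows that $m_k^1\to\varepsilon$ in probability as $k\to\infty$, and this separates the two measures.
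\end{proof}

\end{document}
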